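# At most nine geodesics: the geodesic networks of Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$, we prove that the maximal number of geodesics between two points in the $\gamma$-Liouville quantum gravity (LQG) metric is nine, as conjectured by Gwynne. We also prove that all 27 geodesic networks of the directed landscape occur in $\gamma$-LQG, and that at most two other networks, which we identify, can occur.

## 1. Introduction

Fix $\gamma\in(0,2)$. Let $h$ be a whole-plane Gaussian free field (GFF) and $D_h$ its $\gamma$-LQG metric. For $p\ne q$, the *geodesic network* $\mathcal N(p,q)$ is the union of all geodesics from $p$ to $q$. Almost surely, every network is a finite directed multigraph $G=(V,E)$. Its vertices are $p$, $q$ and the branch points, and its directed paths from $p$ to $q$ are the geodesics.

Write $I=\deg p$ and $J=\deg q$. Let $G^\circ$ be obtained from $G$ by splitting $p$ into $I$ leaves (*sources*) and $q$ into $J$ leaves (*sinks*).

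Let $\mathscr G$ be the class of finite planar directed multigraphs with no directed cycle, a single source $p$ and a single sink $q$, such that

- $G^\circ$ is a forest,
- every vertex other than $p,q$ has degree three, and
- $I,J\le3$.

Dauvergne [Dau, Theorem 1.1] showed that $\mathscr G$ has 27 members up to isomorphism and reversal, and that these are exactly the networks of the directed landscape. We need two more graphs, each with four directed paths from $p$ to $q$:

- $G_{28}$ has two edges $p\to q$, two edges $p\to w$ and one edge $w\to q$.
- $G_{29}$ consists of four parallel edges $p\to q$.

**Theorem 1.** Almost surely, any two points are joined by at most nine $D_h$-geodesics. For each $k\in\{1,\dots,9\}$ some pair is joined by exactly $k$ geodesics. For $k=7,8,9$ the set of such pairs is countably infinite.

**Theorem 2.** Almost surely:

(a) up to reversal, every geodesic network of $D_h$ belongs to $\mathscr G\cup\{G_{28},G_{29}\}$;

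(b) every member of $\mathscr G$ is a geodesic network of $D_h$.

### Previous results

For general $\gamma$, Gwynne [Gw] classified the networks from a typical point and the six networks that occur densely, extending the Brownian map results of Angel, Kolesnik and Miermont [AKM]. He bounded the maximal number of geodesics by 50 (by 23 for small $\gamma$), conjectured the value nine, and asked for a classification of all networks [Gw, Theorem 1.7 and Question 1.9].

Miller and Qian [MQ2] proved the bound nine for the Brownian map, which corresponds to $\gamma=\sqrt{8/3}$. They also restricted its networks to a finite list, without showing that all of them occur. Their proof uses exact independence properties special to that case.

More recently, Bhatia and Kavvadias [BK] proved strong confluence of geodesics for all $\gamma$, which we use as an input. Bhatia, Gwynne and Harper [BGH] proved that 3-star points have dimension at least two.

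We know of no earlier proof of the bound nine for any $\gamma\neq\sqrt{8/3}$, or of Theorem 2 for any $\gamma$. Dauvergne [Dau] predicted that, besides the 27 networks, two more appear for certain $\gamma$. **We do not decide for which $\gamma$ the networks $G_{28}$ and $G_{29}$ occur.** This is the only part of the list of network graphs left open.

### Method

We follow a strategy of Gwynne, Pfeffer and Sheffield [GPS, §§4.2 and 6.2]. Confluence makes distances split at special points, which isolates the geometry near an endpoint. Adding a Gaussian multiple of a bump function then turns statements about almost every length into almost sure statements. They apply this to metric ball boundaries. We use one splitting point per arm and one bump function per edge.

As in [Dau], each independent cycle of a network imposes a linear constraint on the lengths of the arms at $p$ and $q$. In [MQ2, Dau] such constraints are combined with exact exponents, which are unknown for general $\gamma$. We replace the exponents by two facts:

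1. However many arms there are, their length vectors, modulo constants, lie on countably many two-dimensional Lipschitz surfaces.
2. With four or more arms, they fill a set of zero area on these surfaces.

The first fact already gives the bound nine (Section 4). Its proof uses a planar non-alternation property familiar from metric compression [LP]; see [FMW] for a related discrete bound. Distance differences were used to study 3-stars in [BGH], and derivatives of LQG distances under perturbation are studied in [Cai].

## 2. Preliminaries

### The field

Let $\bar g$ denote the average of $g$ on the unit circle. We take $\bar h$ to be a standard Gaussian independent of $h-\bar h$. Compared with the usual normalization, this only multiplies the metric by a random constant.

Let $\xi=\gamma/d_\gamma$, where $d_\gamma$ is the LQG dimension. For a length metric $d$ and a bounded continuous $f$, let $d_f$ be the length metric obtained by weighting $d$-length by $e^{\xi f}$. We write $\mathcal B_r(x)$ for open $d$-balls. We use the following facts.

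**(G1)** [GM1] Almost surely $D_{h+f}=(D_h)_f$ for all continuous $f$. The internal metric on an open set is determined by the field there. Translations and dilations preserve the law of $D_h$ modulo a multiplicative constant.

**(G2)** (Cameron–Martin.) For $\varphi\in C_c^\infty(\mathbb C)$, the law of $h+\varphi$ has density $g\mapsto\exp(\langle g,\varphi\rangle-\frac12\langle\varphi,\varphi\rangle)$ with respect to the law of $h$. Here $\langle g,\varphi\rangle=(g,\varphi)_\nabla+\bar g\bar\varphi$.

**(G3)** [GM2, Lemma 3.1] For each $a>0$ there are $\theta<1$ and $c<\infty$ with the following property. Suppose that each event $E_k$ has probability at least $\theta$ and is determined by $h$, modulo constants, on $\{10^{-k}<|w-z|<6\cdot10^{-k}\}$. Then fewer than $n/2$ of $E_1,\dots,E_n$ occur with probability at most $ce^{-an}$.

Fix a countable family $\Phi$ of nonnegative functions in $C_c^\infty(\mathbb C)$ with the following property. For every compact set inside an open set, and every integer $M\geq1$, some member takes values in $[0,M]$, equals $M$ on the compact set and is supported in the open set.

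The events below lie in the $\sigma$-algebra generated by analytic sets, so they are universally measurable. We use two standard consequences of the area formula for a locally Lipschitz $g:\mathbb R^n\to\mathbb R^n$. It maps null sets to null sets. Also, a measurable set on which its Jacobian exists and is nonzero is null if its image is null.

### The metric

Call a geodesic *unique* if it is the only geodesic between its endpoints, and *rational* if its endpoints are in $\mathbb Q^2$. Call a metric $d$ on $\mathbb C$ *regular* if it satisfies (R1)–(R4) below. By the cited results, $D_h$ is almost surely regular.

**(R1)** It is a geodesic metric inducing the Euclidean topology, and closed bounded sets are compact [GM1; DFGPS, Lemma 3.8].

**(R2)** Rational geodesics are unique [MQ1, Theorem 1.2]. Every proper initial segment of a geodesic from a rational point is unique [GPS, Lemma 3.9].

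**(R3)** Any two points are joined by finitely many geodesics [Gw, Theorem 1.7].

**(R4)** Every segment of a geodesic that contains neither endpoint is unique. If geodesics $P_n$ converge to a geodesic $P$ in the Hausdorff sense, then $P_n\triangle P$ eventually lies in any given neighborhood of the endpoints of $P$ [BK, Proposition 5 and Theorem 2].

Let $d$ be regular. The Arzelà–Ascoli theorem and (R4) give:

**(Conf)** If $P$ is unique, then every geodesic whose endpoints are close enough to those of $P$ coincides with $P$ outside a prescribed neighborhood of these endpoints.

In particular, every interior segment of a geodesic lies in a rational geodesic. Note also that two unique geodesics have connected intersection. Choose a countable set $\mathcal Z$ containing a dense subset of each rational geodesic and the endpoints of the intersection of any two rational geodesics. Then:

**(Z)** The set $\mathcal Z$ is dense in every nontrivial geodesic. It contains every point that is interior to two geodesics but not interior to an arc in their intersection.

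Finally, two geodesics from $p$ to $q$ can meet only at equal times. They differ on only finitely many time intervals, since otherwise switching between them would contradict (R3). So $\mathcal N(p,q)$ is a finite graph. By (Z), its branch points other than $p,q$ lie in $\mathcal Z$.

## 3. Distance profiles of stars

In this section $d$ is regular. For distinct points $\mathbf z=(z_1,\dots,z_k)$, let $S(\mathbf z)$ be the set of $x\notin\{z_1,\dots,z_k\}$ such that the geodesics from $x$ to the $z_i$ are unique and pairwise meet only at $x$. We call these geodesics the *arms* of $x$. Put
$$H_k=\mathbb R^k/\mathbb R(1,\dots,1),\qquad F_{\mathbf z}(x)=(d(x,z_i))_{i\le k}\in H_k,\qquad \Sigma(\mathbf z)=F_{\mathbf z}(S(\mathbf z)).$$

**Lemma 3.** (a) If $k=3$, then $F_{\mathbf z}$ is at most two-to-one on $S(\mathbf z)$.

(b) If $k\ge4$, then $\Sigma(\mathbf z)$ is a countable union of analytic sets, on each of which some linear map $\Theta:H_k\to\mathbb C$ is bi-Lipschitz.

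*Proof.* (a) Fix $v\in\mathbb R^3$ and consider the disjoint open sets
$$O_i=\{y:\ d(y,z_i)-v_i<d(y,z_j)-v_j\text{ for both }j\ne i\}.$$
Let $x\in S(\mathbf z)$ have profile $v$. Then $x$ lies in none of the $O_i$. A point $y\neq x$ on arm $i$ is not on a geodesic from $x$ to $z_j$ for $j\ne i$. So $d(y,z_j)>d(x,z_j)-d(x,y)$, and hence $y\in O_i$.

Suppose there were three such points $x$. For each $i$, their arms to $z_i$ would form a tree that has these three points as leaves and otherwise lies in $O_i$. This gives a planar graph with a $K_{3,3}$ minor, which is impossible.

(b) By the Lindelöf property, it suffices to work near a given $x_0\in S(\mathbf z)$. Number its arms in cyclic order. By the Schoenflies theorem, a homeomorphism of the plane takes them to $k$ radii of the unit disc.

Let $x,y$ be close to $x_0$, and put $g_i=d(x,z_i)-d(y,z_i)$. By uniqueness of the arms, geodesics from $x$ or $y$ to $z_i$ are uniformly close to arm $i$. Suppose that the pairs $\{i,l\}$ and $\{j,m\}$ are interlaced. Then the concatenations of geodesics $z_i\to x\to z_l$ and $z_j\to y\to z_m$ must meet, because they are uniformly close to two paths that cross at $x_0$.

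If a geodesic from $x$ to $z_a$ meets one from $y$ to $z_b$, switching at the meeting point gives
$$d(x,z_b)+d(y,z_a)\le d(x,z_a)+d(y,z_b),$$
that is, $g_b\le g_a$. Hence $\min(g_j,g_m)\le\max(g_i,g_l)$ for all interlaced pairs. So every set $\{j:g_j>c\}$ is a cyclic interval.

Let $\omega=e^{2\pi i/k}$ and $\Theta(g)=\sum_jg_j\omega^j$. Shift the indices cyclically, which does not change $|\Theta(g)|$, so that $g$ is minimal at $k$. Let it be maximal at $j_0$. For $\min g\le c<\max g$ we have $\{j:g_j>c\}=\{a,\dots,b\}$ with $1\le a\le j_0\le b\le k-1$, and
$$\sum_{j=a}^b\omega^j=e^{i\pi(a+b)/k}\,\frac{\sin(\pi(b-a+1)/k)}{\sin(\pi/k)}.$$
This number has modulus at least one. Its argument is within $\pi/2-\pi/k$ of $\pi j_0/k+\pi/2$, which does not depend on $c$. Integrating over $c$ gives
$$|\Theta(g)|\ge\sin(\pi/k)\,(\max g-\min g).$$
Since $g=F_{\mathbf z}(x)-F_{\mathbf z}(y)$, this proves (b). ∎

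**Lemma 4.** Every $\Sigma(\mathbf z)$ is covered by countably many translates of sets $\Sigma(\mathbf z')$ with $\mathbf z'$ rational.

*Proof.* Let $x\in S(\mathbf z)$ and choose a rational $\mathbf z'$ close to $\mathbf z$. By (Conf), each geodesic from $x$ to $z_i'$ passes through the midpoint of arm $i$. Before the midpoint it equals that arm, and after the midpoint it is unique by (R2). It differs from arm $i$ only near $z_i$. So $x\in S(\mathbf z')$.

Choose $y_i\in\mathcal Z$ on the first half of arm $i$. Then
$$d(x,z_i)-d(x,z_i')=d(y_i,z_i)-d(y_i,z_i'),$$
and the right side has countably many possible values. ∎

## 4. A transfer principle, and the bound nine

Let $G$ be an abstract network, that is, a finite acyclic directed multigraph with one source and one sink. For a function $u$ on the vertices of $G^\circ$, let $\nabla u=(u(e^+)-u(e^-))_{e\in E}$, where $e$ runs from $e^-$ to $e^+$. For an $I$-tuple $\mathbf z$ and a $J$-tuple $\mathbf w$, put
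$$\Lambda_G(\mathbf z,\mathbf w)=\{\nabla u:\ u|_{\rm sources}\in\Sigma(\mathbf z),\ \ u|_{\rm sinks}\in-\Sigma(\mathbf w)\}\subset\mathbb R^E,$$
where each restriction is taken modulo constants.

**Proposition 5.** Suppose that almost surely $\Lambda_G(\mathbf z,\mathbf w)$, computed for $D_h$, is Lebesgue null for all $\mathbf z,\mathbf w$. Then almost surely $G$ is not a network of $D_h$.

*Proof.* Given $\chi=(\chi_e)\in\Phi^E$, call a network isomorphic to $G$ *adapted* if, for each $e$, the support of $\chi_e$ meets the network only in the interior of $e$, and $\chi_e$ is not identically zero on $e$. Every copy of $G$ is adapted to some $\chi$.

Suppose $G$ occurs with positive probability. Then for some deterministic $\chi$ an adapted copy occurs with positive probability. Put $d=D_h$ and $d^t=d_{\sum t_e\chi_e}$. Let $\mathcal T$ be the set of $t\in\mathbb R^E$ for which $d^t$ has an adapted copy. By (G1), (G2) and Fubini's theorem, $\mathcal T$ has positive measure with positive probability. We show that it is null whenever $d$ is regular and all its sets $\Lambda_G$ are null.

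Let $t\in\mathcal T$, with adapted network $\mathcal N(p,q)$. Near any point outside the supports, $d$ and $d^t$ have the same distances and the same short geodesics. So by (Z), the interior vertices of the network lie in the set $\mathcal Z$ of the *unperturbed* metric.

For the same reason, we can choose points $z_i\in\mathcal Z$ on the edges leaving $p$, closer to $p$ than any of the supports. Any $d^t$-geodesic from $p$ to $z_i$ extends to a geodesic to $q$, so it is the initial part of the corresponding edge. Hence $p\in S(\mathbf z)$ for the metric $d$, and $d^t(p,z_i)=d(p,z_i)$. Choose $\mathbf w$ near $q$ in the same way.

Removing these short arms realizes $G^\circ$ with a tuple $\mathbf y$ of vertices in $\mathcal Z$. Define the locally Lipschitz map
$$\ell^{\mathbf y}:\mathbb R^E\to\mathbb R^E,\qquad \ell^{\mathbf y}_e(s)=d^s(y_{e^-},y_{e^+}).$$
Taking $u=d^t(p,\cdot)$ shows that $\ell^{\mathbf y}(t)\in\Lambda_G(\mathbf z,\mathbf w)$. This null set depends only on $d$ and $\mathbf y$.

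Using the edge $e$ itself as a competitor gives
$$\ell_e^{\mathbf y}(s)\le\int_e\exp\big(\xi(s_e-t_e)\chi_e\big),$$
where the integral is with respect to $d^t$-length. Equality holds at $s=t$. So if $\ell^{\mathbf y}$ is differentiable at $t$, its derivative is diagonal, with entries $\xi\int_e\chi_e>0$.

By Rademacher's theorem and the area formula, the set of $t$ giving rise to a fixed $\mathbf y$ is null. There are countably many $\mathbf y$, so $\mathcal T$ is null. ∎

If $G^\circ$ has an undirected cycle, all gradients lie in a proper subspace of $\mathbb R^E$. There are countably many abstract networks, so **almost surely $G^\circ$ is a forest for every network $G$.**

Suppose now that $G^\circ$ is a forest with $C$ components. Each component contains a source and a sink, so $C\le\min(I,J)$. Let $\mathcal D\subset\mathbb R^E$ be the space of gradients of functions on the vertices of $G$ itself. Since $\dim\mathcal D=|V|-1$ and $|E|=|V|-2+I+J-C$,
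$$\beta:=\dim(\mathbb R^E/\mathcal D)=I+J-C-1. \tag{1}$$
The set $\Lambda_G(\mathbf z,\mathbf w)$ is invariant under translation by $\mathcal D$, and
$$\Lambda_G(\mathbf z,\mathbf w)/\mathcal D\ \text{ is a linear image of }\ \Sigma(\mathbf z)\times\Sigma(\mathbf w). \tag{2}$$

**Proof of the bound nine.** By Lemma 3(b), or trivially when $k\le3$, every $\Sigma$ is a countable union of Lipschitz images of subsets of $\mathbb R^2$. So the set in (2) has Hausdorff dimension at most four. By Proposition 5, almost surely every network has $\beta\le4$.

Let component $c$ of $G^\circ$ have $I_c$ sources and $J_c$ sinks, and put $n_c=I_c+J_c-1$. By (1), $\sum_cn_c\le5$. A tree has at most one path from a given source to a given sink, so there are at most $\sum_cI_cJ_c$ geodesics. For $n_c=1,2,3,4,5$, the product $I_cJ_c$ is at most $1,2,4,6,9$ respectively, hence at most $\frac95n_c$. The total is at most nine. ∎

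## 5. Forcing geodesics through prescribed points

Both parts of Theorem 2 use the following deterministic lemma. Bump functions are also used to steer geodesics in [GM1, GPS, BK]. Here it is essential that we only *increase* the metric, and only away from a given set.

Let $d$ be regular and let $X\subset\mathbb C$ be closed with bounded complement. A *gate* is a point near which $X$ coincides with a geodesic having that point in its interior. Fix finitely many gates, and suppose that their complement in $X$ has finitely many components. Call the closures of these components *pieces*. Assume that each gate lies in two different pieces.

A path is *shortest in $A$* if it minimizes length among paths in $A$ with the same endpoints.

**Lemma 6.** Let $U$ be an open set containing the gates, and let $\varepsilon,L>0$. There is $\psi\in\Phi$, with support disjoint from $X$, such that the following holds.

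Let $f\ge\psi$ be bounded and continuous with $f=\psi$ on $U$, and let $A\supset U$ be open. Let $Q$ be a $d_f$-shortest path in $A$, of $d_f$-length at most $L$, with endpoints in $X\setminus U$. Cut $Q$ at the gates it visits. Then each segment can be assigned a piece so that:

- the piece contains the endpoints of the segment;
- the segment stays at $d$-distance less than $\varepsilon$ from the piece;
- consecutive segments are assigned different pieces.

*Proof.* Choose $\rho<\varepsilon/10$ so small that the balls $\mathcal B_{10\rho}(y)$ about the gates are disjoint, lie in $U$, and meet $X$ in $P_y((-10\rho,10\rho))$. Here $P_y$ is a unique geodesic with $P_y(0)=y$. Put $y^\pm=P_y(\pm2\rho)$ and
$$X^+=X\cup\bigcup_y\overline{\mathcal B_\rho(y)}.$$

*Step 1: passing through a gate.* We claim that there is $\eta\in(0,\rho/10)$ with the following property. Let $f\geq0$ vanish on $X^+$. Suppose a $d_f$-shortest path in $A$ has endpoints that can be joined in $U$ to $y^-$ and $y^+$, respectively, by paths of $d_f$-length at most $\eta$. Then it passes through $y$.

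By (Conf), choose $\kappa<\rho/4$ so that every $d$-geodesic between the two balls $\mathcal B_\kappa(P_y(\pm\rho/4))$ passes through $y$. Such geodesics lie in $\mathcal B_\rho(y)$, where $f=0$.

The given path has $d_f$-length, and hence $d$-length, at most $4\rho+2\eta$. By compactness and the uniqueness of $P_y$, it meets both $\kappa$-balls if $\eta$ is small enough, regardless of $f$. Between these visits it is no longer than a $d$-geodesic, so it is one. Thus it passes through $y$.

*Step 2: the barrier.* The *trimmed pieces*, obtained by deleting the balls $\mathcal B_\rho(y)$ from the pieces, are disjoint closed sets. Only one is unbounded. Choose $\delta\le\eta/12$ so that they are more than $7\delta$ apart. Choose an integer $M\geq1$ with $Le^{-\xi M}\le\delta$, and put $\delta'=\delta(1+e^{-\xi M})$. Take $\psi\in\Phi$ with $0\le\psi\le M$ and
$$\psi=0\ \text{ on }\{d(\cdot,X^+)\le\delta\},\qquad \psi=M\ \text{ on }\{d(\cdot,X^+)\ge\delta'\}.$$
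The path $Q$ has $d$-length at most $\delta$ in the second set. So it stays within $3\delta$ of $X^+$.

*Step 3: excursions.* A point of $Q$ outside the balls $\mathcal B_{2\rho}(y)$ is within $3\delta$ of exactly one trimmed piece. Label it by that piece. Labelled points within $\delta$ of each other have the same label. So the label can change only across an excursion of $Q$ into one of these balls.

Each end of an excursion into $\mathcal B_{2\rho}(y)$ is within $6\delta$ of $y^-$ or $y^+$, and is labelled by the piece containing that point. Consider an excursion that changes the label or visits $y$. Its $d$-length is at least $3\rho$.

Within $d$-length $2\delta$ of each of its ends, the excursion has a point at distance less than $\delta'$ from $X^+$. A $d$-geodesic from this point to a nearest point of $X^+$ has $d_f$-length at most
$$\delta+e^{\xi M}(\delta'-\delta)=2\delta.$$
It ends on $P_y$ within $10\delta$ of the corresponding point $y^\pm$. So each of the two chosen points is joined to its $y^\pm$, inside $U$, by a path of $d_f$-length at most $12\delta\le\eta$.

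If the excursion changes the label, it visits $y$ by Step 1. If it visits $y$ without changing the label, then a portion of length at least $4\rho-4\delta$ can be replaced by a path of length at most $2\eta$. This is impossible.

So the label changes exactly when $Q$ visits a gate. Assign to each segment its label. The segment stays within $2\rho<\varepsilon$ of that piece, and its endpoints lie in the piece. ∎

## 6. Excluding a fourth arm

### Blocking an annulus

Put
$$A=\{1<|w|<6\},\qquad A'=\{2\le|w|\le5\},\qquad K=\{3\le|w|\le4\}.$$
A *chord* is a path in $A'$, with endpoints on $\partial A'$, that is shortest in $A$. A *crossing* is a chord joining the two boundary circles. Let $\varphi_1,\varphi_2,\dots$ list the members of $\Phi$ supported in $K$.

**Lemma 7.** For every regular $d$ there is $N<\infty$ with the following property.

$(B_N)$ For every finite union $Y$ of $d$-chords that contains a crossing, there is $j\le N$ such that $\operatorname{supp}\varphi_j\cap Y=\emptyset$ and every $d_{\varphi_j}$-crossing meets $Y\cap K$.

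*Proof.* We first show that there are only finitely many sets $P\cap K$ with $P$ a chord. Chords have bounded length, so every sequence of chords has a uniformly convergent subsequence $P_n\to P$. Each portion of a chord of length less than $d(A',\mathbb C\setminus A)$ is a geodesic. Applying (R4) to finitely many overlapping such portions shows that $P_n\triangle P$ eventually lies in any neighborhood of the endpoints of $P$. These endpoints are not in $K$, so eventually $P_n\cap K=P\cap K$. Finiteness follows.

There are therefore only finitely many sets $Y\cap K$. The required property of $\varphi_j$ depends only on $Y\cap K$, so it suffices to find one function for each fixed $Y$.

Near $K$, the set $Y$ is a finite union of unique geodesics. These have connected pairwise intersections, so they form a finite graph. Subdivide it into edges of Euclidean diameter less than $1/10$, and put a gate inside each edge contained in $\operatorname{int}K$. In
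$$X=Y\cup(\mathbb C\setminus\operatorname{int}K),$$
these gates separate the two circles of $\partial A'$. Discard any gate that lies in only one piece.

Let $L$ be the length of a crossing in $Y$, plus the diameters of the two circles for the internal metric of $A\setminus K$. Apply Lemma 6 with $U=\operatorname{int}K$. The resulting $\psi$ is supported in $K\setminus Y$, so every $d_\psi$-crossing has length at most $L$. Its endpoints are in different pieces, so it visits a gate. ∎

### A zero–one argument

Fix distinct points $\mathbf z=(z_1,z_2,z_3)$. For $x\in S(\mathbf z)$, let $\Gamma_x$ be the union of its three arms. An *extra arm* is a nontrivial geodesic from $x$ that meets $\Gamma_x$ only at $x$. If $\varphi\geq0$ is supported away from $\Gamma_x$, then $x$ has the same three unique arms, with the same lengths, for $d_\varphi$.

A *stable rule* is a Borel assignment of a set $\mathcal C(d)\subset S(\mathbf z)$ to each metric $d$ such that, for regular $d$:

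- $\mathcal C(d)$ has at most two points;
- if $x\in\mathcal C(d)$ and $0\le\varphi\in C_c^\infty$ is supported away from $\Gamma_x$, then $x\in\mathcal C(d_\varphi)$.

**Proposition 8.** For a stable rule, almost surely no point of $\mathcal C(D_h)$ has an extra arm.

*Proof.* Suppose otherwise. Then there are a disc $O$ and $\rho>0$ for which the following event $\mathcal A$ has positive probability. There is exactly one point $x\in\mathcal C(D_h)\cap O$, it satisfies $|x-z_i|>\rho$ for all $i$, and it has an extra arm reaching Euclidean distance $\rho$ from $x$.

Regard $h$ as an element of the separable Fréchet space $H^{-1}_{\rm loc}(\mathbb C)$. Choose a compact set $\mathcal K\subset\mathcal A$ of positive probability on which $|\bar h|$ is bounded.

*Good scales.* Call $(z,k)$ *good* if the field $g=h(z+10^{-k}\,\cdot)$ satisfies $|(g,\varphi_j)_\nabla|\le M$ for all $j\le N$, and $D_g$ satisfies $(B_N)$. This event is determined by $g|_A$ modulo constants. Its probability does not depend on $(z,k)$. By Lemma 7, it is as close to one as we like if $N$ and then $M$ are large.

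Let $\zeta_n(x)$ be the point of $10^{-n-1}\mathbb Z^2$ nearest to $x$, with ties broken by a fixed rule. The set $\zeta_n(O)$ has at most a constant times $100^n$ points. By (G3) and a union bound, we can fix $N,M$ so that
$$\mathbb P\big[\text{each }z\in\zeta_n(O)\text{ has at least }n/2\text{ good scales }k\le n\big]\to1. \tag{3}$$

*Destroying the extra arm.* Put $\varphi_j^{z,k}=\varphi_j(10^k(\cdot-z))$, and fix $k_0$ with $7\cdot10^{-k_0}<\rho$. Suppose that $h\in\mathcal K$, that $k_0\le k\le n$, and that $(z,k)$ is good, where $z=\zeta_n(x)$.

In the rescaled picture, let $Y$ be the union of the maximal subarcs of the three arms that lie in $A'$ and meet $K$. It is a finite union of chords, it contains a crossing, and $Y\cap K=\Gamma_x\cap K$. Take $j$ from $(B_N)$.

For the field $h+\varphi_j^{z,k}$, the point $x$ is still selected by $\mathcal C$ and has the same arms. But every geodesic from $x$ reaching distance $\rho$ contains a crossing, so it meets $\Gamma_x\setminus\{x\}$. Hence $h+\varphi_j^{z,k}\notin\mathcal A$.

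*Counting.* The $L^2$ norms of the functions $\varphi_j^{z,k}$, $j\le N$, tend to zero as $k\to\infty$, uniformly in $z$. So there are closed neighborhoods $\mathcal K_k\downarrow\mathcal K$ containing all the sets $\mathcal K+\varphi_j^{z,k}$.

Let $\mathcal E_z$ be the set of fields $g\in\mathcal K_k\setminus\mathcal K$ with $z\in\zeta_n(\mathcal C(D_g))$. We have just shown that $h+\varphi_j^{z,k}\in\mathcal E_z$. The density in (G2), evaluated at this shifted field, is at most a constant $c_1$ independent of $z,k,n$. This follows from goodness, the bound on $\bar h$, and the scale invariance of the Dirichlet energy.

Almost surely $h$ lies in at most two of the sets $\mathcal E_z$. Therefore
$$\mathbb P\big[h\in\mathcal K,\ (\zeta_n(x),k)\text{ is good}\big]\le c_1N\sum_z\mathbb P[h\in\mathcal E_z]\le2c_1N\,\mathbb P[h\in\mathcal K_k\setminus\mathcal K].$$
The right side does not depend on $n$ and tends to zero as $k\to\infty$. So the sum of the left side over $k\le n$ is $o(n)$. By (3), this sum is at least $\frac n2(\mathbb P[h\in\mathcal K]-o(1))$, a contradiction. ∎

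**Corollary 9.** Almost surely, every vertex of a network other than its endpoints has degree three.

*Proof.* For a rational triple $\mathbf z$, let $\mathcal C(d)$ consist of the points of $S(\mathbf z)$ that lie on both the geodesic from $z_1$ to $z_3$ and the geodesic from $z_2$ to $z_3$. Such a point is the first meeting point of these two geodesics, and both geodesics lie in its three arms. So this is a stable rule.

Let $w$ be an interior vertex of degree at least four. Reversing the network if necessary, assume that $w$ has at least two incoming edges. Choose interior points $u_1,u_2$ on two incoming edges and $u_3$ on an outgoing edge. Choose rational $z_i$ close to $u_i$.

By (R4) and (Conf), the geodesics from $z_1$ and $z_2$ to $z_3$ follow these edges near $w$. Since they are unique, they are disjoint before $w$ and equal after it. So $w\in\mathcal C(d)$. A short part of a fourth edge is an extra arm, contradicting Proposition 8. ∎

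**Corollary 10.** Almost surely, for every $k\ge4$ and every $k$-tuple $\mathbf z$, the set $\Sigma(\mathbf z)$ is covered by countably many Lipschitz images of null subsets of $\mathbb R^2$.

*Proof.* By Lemma 4 we may fix a rational $\mathbf z$. For a sub-triple $\mathbf z'$ and $v\in H_3$, the rule
$$\mathcal C(d)=\{x\in S(\mathbf z'):F_{\mathbf z'}(x)=v\}$$
is stable by Lemma 3(a). Every point of $S(\mathbf z)$ lies in $S(\mathbf z')$ and has an extra arm. By Proposition 8 and Fubini's theorem in $v$, almost surely the projection of $\Sigma(\mathbf z)$ onto each triple of coordinates is null in $H_3$.

Take one of the sets in Lemma 3(b). Write it as $g(B)$, where $B\subset\mathbb R^2$ is measurable, $g:\mathbb R^2\to H_k$ is Lipschitz, and $\Theta\circ g$ is the identity on $B$. Then the derivative of $g$ has rank two almost everywhere on $B$.

Suppose $B$ has positive measure. Then for some $i<j<k$, the map $(g_i-g_k,\,g_j-g_k)$ has nonzero Jacobian on a subset of $B$ of positive measure. By the area formula, the projection of $\Sigma(\mathbf z)$ onto the coordinates $i,j,k$ is not null. This is a contradiction, so $B$ is null. ∎

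**Proof of Theorem 2(a).** We know that $G^\circ$ is a forest and that interior vertices have degree three. If $I,J\le3$, then $G\in\mathscr G$.

Otherwise, after reversal, $I\ge4$. Put $m=\min(J-1,2)$. By Corollary 10 and Lemma 3, the product $\Sigma(\mathbf z)\times\Sigma(\mathbf w)$ is covered by countably many Lipschitz images of null subsets of $\mathbb R^{2+m}$. By (2) and Proposition 5, $G$ does not occur if $\beta\ge2+m$. So by (1),
$$3\le I-1\le I+J-C-1\le\min(J,3).$$
This forces $I=4$ and $C=J\in\{3,4\}$. If $J=4$, then $G^\circ$ consists of four edges and $G=G_{29}$. If $J=3$, it consists of two edges and one tree with two sources and one sink, so $G=G_{28}$. ∎

## 7. All 27 networks occur

**Proof of Theorem 2(b).** Fix $G\in\mathscr G$ and write $d=D_h$. We construct perturbations of $d$ that contain $G$ for a set of parameters of positive measure.

*Step 1: a supply of stars.* Networks with $(I,J)=(3,1)$ exist almost surely [Gw, Theorem 1.5]. They have $\beta=2$. By Proposition 5, (2) and Lemma 4, with positive probability $\Sigma(\mathbf z)$ is non-null in $H_3$ for some rational triple $\mathbf z$. We work on this event.

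Call $x\in S(\mathbf z)$ *essential* if $F_{\mathbf z}(S(\mathbf z)\cap O)$ is non-null for every neighborhood $O$ of $x$. By the Lindelöf property, the other points have null image. So there are infinitely many essential points.

*Step 2: a skeleton.* Choose distinct essential points $x_v$, $v\in V$. At $x_v$ keep $\deg v$ of the three arms, shortened so that the resulting stars are disjoint.

Since $G$ is planar, the Schoenflies theorem lets us extend these stars to an embedding of $G$ by disjoint arcs joining their tips. Replace each arc by a uniformly close concatenation of short geodesics with the same endpoints. We can arrange that these connecting paths are disjoint, and that each meets the stars only in the outer quarters of its own two arms. Let $\lambda$ be the total length of the arms and connecting paths.

Let $X$ be the union of the stars, the connecting paths, small closed $d$-balls about $x_p$ and $x_q$, and the closed exterior of a large disc. On each arm, put a gate a quarter of the way from the center. Each edge $e$ then has a gate $a_e$ near its tail and a gate $b_e$ near its head. There is one piece $X_v$ for each vertex, one piece $X_e$ for each edge, and the exterior piece.

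Let $m_e$ be the midpoint of the arm at the tail of $e$. Choose $\sigma$ so small that $\mathcal B_{3\sigma}(m_e)$ meets $X$ only in that arm and meets no piece other than $X_e$. Choose $\chi_e\in\Phi$ equal to $1$ on $\mathcal B_\sigma(m_e)$ and supported in $\mathcal B_{2\sigma}(m_e)$.

Let $W_v,W_e$ be the open $\varepsilon$-neighborhoods of the pieces for $d$, with $\varepsilon<\sigma/4$. Only $W_e$ meets the support of $\chi_e$. Deleting $\mathcal B_{\sigma/4}(m_e)$ splits $X_e$ into two disjoint compact sets. So for $\varepsilon$ small, every path in $W_e$ from $a_e$ to $b_e$ meets $\mathcal B_{\sigma/2}(m_e)$.

Apply Lemma 6 with this $\varepsilon$ and $L=5\lambda|V|$. Take for $U$ a neighborhood of the gates that misses the supports of the $\chi_e$ and the two small balls. With the resulting $\psi$, put
$$f_t=\psi+\sum_et_e\chi_e,\qquad t\in[0,T]^E,$$
where $T>0$ satisfies $\sigma e^{\xi T}\ge L$.

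Let $\ell_e(t_e)$ be the internal $d_{f_t}$-distance from $a_e$ to $b_e$ in $W_e$. It is a Lipschitz function of $t_e$ alone, with
$$\ell_e(0)\le\lambda,\qquad \ell_e(T)\ge L. \tag{4}$$
For gates $y,y'$ of $X_v$, let $c(y,y')\le\lambda$ be their internal $d_{f_t}$-distance in $W_v$. It does not depend on $t$.

*Step 3: tuning the lengths.* Take $x,x'\in S(\mathbf z)$ close enough to $x_p,x_q$ respectively. By (Conf), the relevant arms of $x$ pass through the gates $a_e$ of $X_p$ and lie in $X_p$ until then. Since $f_t\ge0$ vanishes on $X_p$, these initial parts are unique $d_{f_t}$-geodesics, and they meet only at $x$. Moreover, if $a_e$ is on arm $i$, then
$$d(x,a_e)=d(x,z_i)-d(a_e,z_i)\le\lambda. \tag{5}$$
The same statements hold for $x'$.

Choose a bijection $n:V\to\{0,\dots,|V|-1\}$ that increases along edges. Choose any numbers $s_v\in[5\lambda n(v),5\lambda n(v)+\lambda]$. Call $x$, $x'$ and the gates *marked points*, and define a function $u$ on them as follows.

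- At $p$, put $u(x)=s_p$ and $u(a_e)=s_p+d(x,a_e)$.
- At $q$, put $u(x')=s_q$ and $u(b_e)=s_q-d(b_e,x')$.
- At an interior vertex $v$ with a single incoming gate $y$, put $u(y)=s_v$, and $u(y')=s_v+c(y,y')$ at each outgoing gate $y'$.
- At an interior vertex $v$ with a single outgoing gate $y$, put $u(y)=s_v$, and $u(y')=s_v-c(y',y)$ at each incoming gate $y'$.

These cases are exhaustive because interior vertices have degree three. We have $2\lambda\le u(b_e)-u(a_e)\le L$ for every edge. So by (4) there is $t\in[0,T]^E$ with
$$\ell_e(t_e)=u(b_e)-u(a_e)\qquad\text{for all }e\in E. \tag{6}$$

*Step 4: if (6) holds and $d_{f_t}$ is regular, its network $\mathcal N(x,x')$ is isomorphic to $G$.*

Along any directed path of $G$ from $p$ to $q$, join consecutive marked points by geodesics. The resulting path has length at most $s_q-s_p\le L$. So Lemma 6 applies to every geodesic from $x$ to $x'$, and cuts it into segments that alternate between vertex pieces and edge pieces.

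Each segment has length at least the absolute increment of $u$ between its endpoints. For edge pieces this is (6). For vertex pieces it follows from the definition of $u$ and the triangle inequality.

Hence $d_{f_t}(x,x')=s_q-s_p$, and a geodesic cannot traverse an edge piece backwards. So the sequence of marked points on any geodesic is that of a directed path of $G$. Conversely, the concatenation above is a geodesic for each directed path. It visits no further gate, because a directed path from $p$ to $q$ cannot properly contain another.

The segment between two consecutive marked points is unique, by Step 3 at the two ends and by (R4) elsewhere.

Segments assigned to different pieces meet only at gates. Otherwise we could switch at a common point and obtain a geodesic on which the start of one segment and the end of the other are consecutive marked points. But on a directed path each marked point determines the pieces before and after it, so the two pieces would be equal.

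Thus each edge piece contributes an arc, and $X_p,X_q$ contribute stars with $I$ and $J$ arms. Each other vertex piece contributes two unique geodesics with one common endpoint, neither containing the other's second endpoint. These merge or split exactly once. So the network is isomorphic to $G$.

*Step 5: positive probability.* Let $x$, $x'$ and $(s_v)$ vary. Up to a fixed translation, the right side of (6) is the gradient of the function on $G^\circ$ with values $u(a_e)$ at the sources, $s_v$ at the interior vertices and $u(b_e)$ at the sinks.

By (5) and the choice of essential points, these functions fill a set of positive Lebesgue measure. Since $G^\circ$ is a forest, the gradient map onto $\mathbb R^E$ is surjective. So the right sides of (6) also fill a set of positive measure. As $t\mapsto(\ell_e(t_e))_e$ is Lipschitz, the set of $t$ solving (6) for some choice of $x,x',(s_v)$ is not null.

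Suppose that $G$ almost surely did not occur. Use (G1), (G2), Fubini's theorem and the countability of $\Phi$. Almost surely, for all choices of $\psi,\chi_e\in\Phi$ and almost every $t$, the metric $d_{f_t}$ would be regular and have no network $G$. This contradicts Step 4. So $G$ occurs with positive probability.

*Step 6: probability one.* The occurrence of $G$ is a translation-invariant event determined by $h$ modulo constants. Translations act ergodically on this Gaussian field, because the covariance of its pairings with two mean-zero test functions tends to zero as one of them is translated to infinity. So $G$ occurs almost surely. ∎

**End of the proof of Theorem 1.** The bound nine was proved in Section 4.

For $I,J\le3$, the class $\mathscr G$ contains a graph in which $I$ arms merge into one trunk, which then splits into $J$ arms. It has $IJ$ geodesics, which gives the values $1,2,3,4,6,9$.

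For the other values, let two arms from $p$ merge into a trunk. Let $j$ branches leave it on the right for $q$. Then let a third arm from $p$ join on the left, and let the trunk end in $J-j$ arms at $q$. This graph is in $\mathscr G$ and has $3J-j$ geodesics. The choices $(J,j)=(2,1),(3,2),(3,1)$ give $5,7,8$. By Theorem 2(b), all nine values occur.

By Theorem 2(a), a network with at least seven geodesics has $I=J=3$ and $G^\circ$ connected. Cut its arms at triples $\mathbf z,\mathbf w$ in $\mathcal Z$, so that all vertices of $G^\circ$ lie in $\mathcal Z$. Their positions determine the edge lengths. Since $G^\circ$ is connected, they also determine $F_{\mathbf z}(p)$ and $F_{\mathbf w}(q)$. By Lemma 3(a), this leaves at most four pairs $(p,q)$. So there are only countably many such pairs.

For each $k\in\{7,8,9\}$, the set of pairs joined by exactly $k$ geodesics is nonempty and has a translation-invariant law. It is therefore almost surely infinite. ∎
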